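\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[headings]{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\dO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\coker}{coker}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{A Whitehead theorem for finitely generated rings}
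\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F35, 14F20}
\keywords{\'etale homotopy theory, universal homeomorphism, arithmetic scheme}
\maketitle

\begin{quotation}
\noindent\small{\bf Abstract} --- A morphism of affine schemes of finite type over $\bZ$, or over an algebraically closed field of characteristic $p>0$, is an \'etale homotopy equivalence only if it is a universal homeomorphism. For smooth schemes over such a field or over $\bZ[1/N]$, $N\geq 2$, it suffices that the target be affine.
\end{quotation}

\section{Introduction}

The \'etale homotopy type cannot distinguish between universally homeomorphic schemes. Over a field of characteristic $0$ it forgets much more: the projection $\bA^1\times Y\to Y$ is an equivalence, and so is every self-map of $\bA^n$.

In characteristic $p>0$, Holschbach, Schmidt and Stix \cite{HSS} proved that the map from a smooth variety to a point is an equivalence only if it is an isomorphism. One would like to know all the equivalences, and to know on which side of this divide the schemes over $\bZ$ lie. We answer both questions for affine schemes, with no hypothesis on singularities or flatness.

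\begin{thm}\label{thm:main}
Let $R$ be $\bZ$ or an algebraically closed field of positive characteristic, and let $f:X\to Y$ be a morphism of affine schemes of finite type over $R$. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $f$ is a universal homeomorphism.
\item $f$ is an \'etale homotopy equivalence.
\item $f^*:\rH^i(Y,\bZ/p)\to\rH^i(X,\bZ/p)$ is bijective for all $i$ and all primes $p$.
\end{enumerate}
\end{thm}

Only the implication from (c) to (a) needs proof. In characteristic $p$ one may expect it, because affine schemes there have very large fundamental groups. Over $\bZ$ this reason is absent: $\bA^n_\bZ$ is simply connected and its geometric generic fibre is contractible. Nevertheless, by Theorem~\ref{thm:main}, an endomorphism of $\bA^n_\bZ$ is an equivalence only if it is an automorphism.

\begin{cor}\label{cor:contractible}
No affine scheme of finite type over $\bZ$ is \'etale contractible.
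\end{cor}

For smooth schemes, the affineness of $X$ becomes part of the conclusion.

\begin{thm}\label{thm:smooth}
Let $R$ be an algebraically closed field of positive characteristic, or $R=\bZ[1/N]$ with $N\geq2$. Let $f:X\to Y$ be a morphism of smooth separated $R$-schemes of finite type, with $Y$ affine. If $f$ is an \'etale homotopy equivalence, then it is a universal homeomorphism.
\end{thm}

The case where $R$ is a field and $Y$ is a point is \cite[Theorem 1]{HSS}. The case $Y=\Spec\bZ[1/N]$ says that a smooth contractible variety of positive dimension over $\bQ$ never spreads out to a scheme that is contractible relative to the base.

Our method also distinguishes morphisms up to homotopy.

\begin{thm}\label{thm:faithful}
Let $f,g:X\to Y$ be morphisms of affine schemes of finite type over $\bZ$, with $X$ integral and $f(X_\bQ)$ infinite. If $f$ and $g$ induce the same map on $\rH^2(-,\bZ/p)$ for infinitely many $p$, in particular if they are \'etale homotopic, then $f=g$.
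\end{thm}

In all three proofs regular functions produce cohomology classes. In characteristic $p$ these are Artin--Schreier classes in $\rH^1$, see Section~\ref{sec:charp}. In mixed characteristic they are classes in $\rH^2$ supported on the fibre at $p$, see Section~\ref{sec:mixed}. The cokernel of $f^*$ at one large prime controls the generic fibre, and the kernel of $f^*$ at $p$ then controls integrality at $p$. These arguments work modulo finite groups, so they leave an error of dimension at most $1$. In Section~\ref{sec:curves} we remove it by counting archimedean places. Theorem~\ref{thm:smooth} is proved in Section~\ref{sec:smooth}.

\begin{rmk}
We describe the relation to earlier work, and what is left open.
\begin{enumerate}[label=(\arabic*)]
\item Barwick, Glasman and Haine show that a morphism of finite type inducing an equivalence of Galois categories is a universal homeomorphism \cite[Proposition 14.1.7]{BGH}. Over infinite finitely generated fields, Voevodsky \cite{Voe} and Carlson, Haine and Wolf \cite{CHW} reconstruct schemes from their \'etale topoi. These invariants retain the underlying topological space of the scheme. Theorem~\ref{thm:main} uses only global cohomology with constant coefficients.
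\item Achinger \cite{Ach} proved that connected affine $\bF_p$-schemes are $K(\pi,1)$ spaces. Schmidt and Stix \cite{SS} obtained anabelian theorems for the homotopy types of smooth subvarieties of products of hyperbolic curves. In both settings the fundamental group is large.
\item Lemma~\ref{lem:classes}(2) below is essentially known. It is a case of the computation of $p$-adic vanishing cycles by Bloch and Kato \cite{BK}, and the version for discretely valued fields is due to Kurihara \cite{Kur}. Step~2 in the proof of Theorem~\ref{thm:smooth} is the big divisor argument of \cite{HSS}, applied to a generic fibre.
\item Our theorems concern given morphisms. We do not claim that schemes with abstractly equivalent homotopy types are homeomorphic. We also do not classify the equivalences with non-affine target, and we do not know whether Theorem~\ref{thm:smooth} holds for $N=1$. See Section~\ref{sec:examples} for what can go wrong.
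\end{enumerate}
\end{rmk}

\subsection*{Notation}
Cohomology is \'etale cohomology, and homotopy types are profinitely completed. Thus an \'etale homotopy equivalence is a morphism inducing isomorphisms on $\pi_0$, on $\pi_1$, and on cohomology with finite locally constant coefficients \cite[Theorem 4.3]{AM}. A morphism satisfying (c) is a \emph{cohomology equivalence}. An \emph{isogeny} is a homomorphism of abelian groups with finite kernel and cokernel. We write $\dO(X)=\rH^0(X,\dO_X)$ and $X_p=X\otimes\bF_p$.

\section{Positive characteristic}\label{sec:charp}

\subsection{Testing on curves}
Let $f:X\to Y$ be a morphism of affine schemes of finite type over a perfect field. We call $f$ \emph{almost injective} if it is finite, and radicial over the complement of finitely many closed points of $Y$.

A \emph{test curve} is a reduced closed subscheme $C\subseteq X$ of pure dimension $1$ such that the closure $D$ of $f(C)$ is irreducible and is dominated by every component of $C$. Here $D$ may be a point. A test curve gives a map of normalisations $\tilde C\to\tilde D$.

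\begin{lem}\label{lem:test}
If $\tilde C\to\tilde D$ is finite and radicial for every test curve, then $f$ is almost injective.
\end{lem}

\begin{proof}
Embed $X$ as a dense open in a projective $Y$-scheme $\bar X$. If $X\neq\bar X$, there is an irreducible curve in $\bar X$ that meets both $X$ and its complement. Its intersection with $X$ is a test curve that is not finite over $Y$, contrary to the assumption. So $f$ is proper and affine, hence finite.

The set of points of $Y$ whose geometric fibre has at least two points is constructible. If it were infinite, it would contain the generic point of a curve $D$. The components of $f^{-1}(D)$ that dominate $D$ would then form a test curve for which $\tilde C\to\tilde D$ is not radicial.
\end{proof}

\subsection{Artin--Schreier classes}
Let $k$ be a finite or algebraically closed field of characteristic $p$, and put $\wp(a)=a^p-a$. For an affine $k$-scheme $X$ we have $\rH^1(X,\bZ/p)=\dO(X)/\wp\dO(X)$, and $\rH^i(X,\bZ/p)=0$ for $i\geq2$.

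\begin{lem}\label{lem:AS}
Let $K$ be the function field of a curve over $k$, let $h\in K^\times$ and $t\in K\setminus K^p$, and let $v$ be a pole of $t$, with valuation ring $\dO_v$. Then $h\cdot\bF_p[t]$ has infinite image in $K/(\wp K+\dO_v)$.
\end{lem}

\begin{proof}
Replacing $h$ by $ht$ if necessary, we may assume $dh\neq0$. If the image is finite, then for some $m$ and infinitely many $n$ we can write
\[
a:=h\,(t^n-t^m)^p=b^p-b+u,\qquad b\in K,\ u\in\dO_v .
\]
As $n$ grows, $v(a)$ tends to $-\infty$, and then $v(b)=v(a)/p$. From $da=du-db$ we get $v(da)\geq v(a)/p-1$. But $v(da)=v(a)+v(dh/h)$, which is a contradiction for large $n$.
\end{proof}

\begin{prop}\label{prop:charp}
Let $f:X\to Y$ be a morphism of affine $k$-schemes of finite type that induces an isogeny on $\rH^1(-,\bZ/p)$. Then $f$ is almost injective and $Y\setminus f(X)$ is finite.
\end{prop}

\begin{proof}
\textit{Step 1:} Let $C$ be a test curve. The cokernel $M$ of $\dO(X)\to\dO(\tilde C)$ has finite dimension over $k$. Hence $M/\wp M$ is finite, and even zero if $k$ is algebraically closed. So the image of $\rH^1(X,\bZ/p)$ in $\rH^1(\tilde C,\bZ/p)$ has finite index, and the same holds for the image of $\rH^1(Y,\bZ/p)$. Therefore
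\[
Q=\dO(\tilde C)\big/\big(\dO(\tilde D)+\wp\dO(\tilde C)\big)
\]
is finite.

Suppose that $\tilde C\to\tilde D$ is not finite. Then all functions from $\tilde D$ are regular at some point $v$ at infinity of $\tilde C$. By Riemann--Roch, some $t\in\dO(\tilde C)$ has a pole of order prime to $p$ at $v$. Lemma~\ref{lem:AS} with $h=1$ shows that $Q$ is infinite, a contradiction.

\smallskip
\textit{Step 2:} Suppose that $\tilde C\to\tilde D$ is finite but not radicial. Factor it as a universal homeomorphism $\tilde C\to C_1$ of smooth curves followed by a generically \'etale map $C_1\to\tilde D$ of degree greater than $1$. Replacing $\tilde C$ by $C_1$ does not change $Q$. Let $W$ be the normalisation of a component of $C_1\times_{\tilde D}C_1$ that is not contained in the diagonal. The image of
\[
\mathrm{pr}_1^*-\mathrm{pr}_2^*:\dO(C_1)\to\dO(W)
\]
is a non-zero $\dO(\tilde D)$-module, and its image modulo $\wp\dO(W)$ is a quotient of $Q$. This module contains $h\cdot\bF_p[t]$ with $h\neq0$ and $t\in\dO(\tilde D)$ not a $p$-th power. By separability $t$ is not a $p$-th power on $W$ either. This contradicts Lemma~\ref{lem:AS}. By Lemma~\ref{lem:test}, $f$ is almost injective.

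\smallskip
\textit{Step 3:} If the open set $Y\setminus f(X)$ is infinite, it meets an irreducible curve $D\subseteq Y$. Choose $h\in\ker(\dO(Y)\to\dO(X))$ that is non-zero on $D$, and $t\in\dO(Y)$ that is not a $p$-th power in $k(D)$. By Lemma~\ref{lem:AS}, the functions in $h\cdot\bF_p[t]$ give infinitely many classes in the kernel of $f^*$, a contradiction.
\end{proof}

The next statement proves Theorem~\ref{thm:main} over a field.

\begin{cor}\label{cor:field}
Let $k$ be algebraically closed. A morphism $f:X\to Y$ of affine $k$-schemes of finite type that induces bijections on $\rH^0(-,\bZ/p)$ and $\rH^1(-,\bZ/p)$ is a universal homeomorphism.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:charp}, $f$ is finite and the cone of $\bZ/p\to f_*\bZ/p$ has finite support. The cohomology of this cone vanishes, and it is the direct sum of the stalks. So $f$ is bijective on $k$-points.
\end{proof}

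\section{Mixed characteristic}\label{sec:mixed}

\subsection{Classes attached to functions}
Fix a prime $p$. For a scheme $X$ let $i:X_p\to X$ and $j:X[1/p]\to X$ be the inclusions, and put
\[
\rH^n_p(X)=\rH^n_{X_p}(X,\bZ/p),\qquad \Psi^n(X)=\rH^n(X_p,i^*\rR j_*\bZ/p).
\]
There is a natural exact sequence
\begin{equation}\label{eq:les}
\cdots\to\rH^n_p(X)\to\rH^n(X_p,\bZ/p)\to\Psi^n(X)\xrightarrow{\ \partial\ }\rH^{n+1}_p(X)\to\cdots.
\end{equation}
Let $X$ be of finite type over $\bZ$. Then the groups $\rH^n(X[1/p],\bZ/p)$ are finite, because the direct images on $\Spec\bZ[1/p]$ are constructible \cite[Finitude, Th\'eor\`eme 1.1]{SGA} and constructible sheaves there have finite cohomology \cite[II, \S\S2--3]{Mil}. Hence
\begin{equation}\label{eq:isogeny}
\rH^n_p(X)\to\rH^n(X,\bZ/p)\quad\text{is an isogeny.}
\end{equation}
Note also that $i^*\rR j_*F$ depends only on the restriction of $F$ to $X_\bQ$. In particular, a finite morphism that is an isomorphism over $\bQ$ induces an isomorphism on $\Psi^n$.

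Let $O$ be the henselisation of $\bZ_{(p)}$, and let $O'=O[\lambda]$ with $\lambda^{p-1}=-p$. The ring $O'$ contains a primitive $p$-th root of unity, which we fix. Its Galois group $\Delta$ over $O$ has order $p-1$, and $\sigma(\lambda)/\lambda$ is the Teichm\"uller lift of $\omega(\sigma)$, where $\omega:\Delta\to\bF_p^\times$ is the cyclotomic character. For any scheme $X$, with $X'=X\otimes O'$, we have $\Psi^n(X)=\Psi^n(X')^\Delta$.

For $a\in\dO(X)$, the function $1+\lambda a$ is invertible near $X'_p$. It therefore has a Kummer class in $\Psi^1(X')$. Let $\theta(a)\in\Psi^1(X)$ be the average of this class over $\Delta$, and put
\[
\delta(a)=\partial\theta(a)\in\rH^2_p(X).
\]
Both maps are natural in $X$. We do not assert that they are additive. On $X'$, the class $\theta(a)$ is the Kummer class of
\begin{equation}\label{eq:u}
u(a)=\prod_{\sigma\in\Delta}\big(1+\sigma(\lambda)a\big)^{n_\sigma}\equiv1+\lambda a\pmod{\lambda^2},
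\end{equation}
where the $n_\sigma$ are positive integers congruent to $-\omega(\sigma)^{-1}$ modulo $p$.

\begin{lem}\label{lem:classes}
These classes have the following properties.
\begin{enumerate}[label=(\arabic*)]
\item $\theta(p^2b)=0$ for all $b\in\dO(X)$.
\item For $p$ odd and $X$ smooth over $\bZ$, there is a natural isomorphism $\rH^2_p(X)\simeq\dO(X_p)$ that sends $\delta(a)$ to $a\bmod p$.
\item Let $V$ be a finitely generated normal domain of characteristic $0$ and dimension at least $2$. Let $\xi\subset V$ be a prime of height $1$ containing $p$, and let $g\in V\setminus\xi$. Then $\delta(gV)$ is an infinite subset of $\rH^2_p(\Spec V)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Subtract $1$ from both sides of $(1+\lambda px)^p=1+\lambda p^2b$ and divide by $\lambda p^2$. The result has the form $x+\lambda P(x)=b$ with $P\in O'[x]$. Near $\lambda=0$ this equation defines an \'etale neighbourhood of $X'_p$, on which $1+\lambda p^2b$ is a $p$-th power.

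\smallskip
(2) Since $j_*\bZ/p=\bZ/p$, we have $\rH^2_p(X)=\rH^0(X,\rR^1j_*\bZ/p)$. We check on stalks that $\theta$ induces an isomorphism $i_*\dO_{X_p}\simeq\rR^1j_*\bZ/p$.

Let $S$ be the strict henselisation at a point of $X_p$. Then $S'=S\otimes_OO'$ is a strictly henselian regular local ring with $S'/\lambda=S/p$. By Kummer theory, the stalk $\rH^1(S[1/p],\bZ/p)$ is the $\omega$-eigenspace of
\[
M=S'[1/p]^\times\otimes\bZ/p .
\]
Put $U^m=1+\lambda^mS'$. We have $(1+\lambda x)^p=1+\lambda^p\big(x^p-x+\lambda P(x)\big)$ for a polynomial $P$, so $(U^1)^p=U^p$ by Hensel's lemma. Since $S/p$ is reduced, a $p$-th root of an element of $U^1$ lies in $U^1$. Thus $U^1/U^p$ is a subgroup of $M$. The quotient is generated by $\lambda$ and $S^\times$, so $\Delta$ acts trivially on it. On $U^m/U^{m+1}\simeq S/p$ the group $\Delta$ acts through $\omega^m$. As $\omega\neq1$, and $\omega^m\neq\omega$ for $2\leq m\leq p-1$, the $\omega$-eigenspace of $M$ is identified with $U^1/U^2\simeq S/p$. By \eqref{eq:u}, the class $\theta(a)$ corresponds to $a\bmod p$.

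\smallskip
(3) Let $S$ be the strict henselisation of $V_\xi$ and $K$ its fraction field, so that $\rH^2_p(\Spec S)=\rH^1(K,\bZ/p)$. Let $\pi$ be a uniformiser of $K(\lambda)$, and write $\lambda=\varepsilon\pi^m$ with $\varepsilon$ a unit. Since $[K(\lambda):K]<p$, the residue field $\kappa$ of $K(\lambda)$ is a separable closure of that of $\xi$. We denote residues by a bar.

Suppose that $\delta(a)=\delta(b)$ and $\bar a\neq\bar b$. Then $u(a)/u(b)=(1+y)^p$ for some $y\in K(\lambda)$, necessarily with $\bar y=0$. Since $\lambda$ divides $p$, the congruence \eqref{eq:u} gives
\[
y^p\equiv\lambda(a-b)\pmod{\lambda\pi}.
\]
It follows that $p$ divides $m$ and that $\bar\varepsilon(\bar a-\bar b)\in\kappa^p$.

The ring $V/\xi$ has positive dimension, so there is $t\in V$ with $\bar t\notin\kappa^p$. In particular $\bar t$ is transcendental over $\bF_p$. Choose $h\in\{g,gt\}$ with $\bar\varepsilon\bar h\notin\kappa^p$. By the previous paragraph, the classes $\delta(ht^{pn})$ for $n\geq0$ are pairwise distinct.
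\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:faithful}]
After shrinking $X$ we may assume that it is smooth over $\bZ$. Let $p$ be one of the given primes, odd and so large that $f$ is non-constant on every component $X_1$ of $X_p$. By Lemma~\ref{lem:classes}(2), the map $f^*-g^*:\dO(Y)\to\dO(X_p)$ takes values in the finite kernel of \eqref{eq:isogeny}.

Let $e$ be its composite with the restriction to $X_1$. Then $A_0=\ker(e)$ is a subring of finite index in $\dO(Y)$, so $f^*A_0$ is infinite in the domain $\dO(X_1)$. We have $e(a_0a)=f^*(a_0)\,e(a)$ for $a_0\in A_0$. As $e$ has finite image, this forces $e=0$. Thus $f$ and $g$ agree modulo infinitely many primes, and so $f=g$.
\end{proof}

\subsection{The generic fibre}
For the rest of this section, $f:X\to Y$ is a morphism of reduced affine schemes of finite type over $\bZ$.

We use generic freeness in the form of \cite[Lemma 8.1]{HR}: the cokernel of a homomorphism of finitely generated rings becomes a free $\bZ[1/N]$-module after inverting a suitable $N$. In particular, for large $p$, such a cokernel is finite modulo $p$ if and only if it has finite rank.

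\begin{prop}\label{prop:generic}
If $\rH^2_p(Y)\to\rH^2_p(X)$ has finite cokernel for all $p$, then $f_\bQ$ is almost injective.
\end{prop}

\begin{proof}
Let $C\subseteq X_\bQ$ be a test curve. Spread out $\tilde C\to\tilde D$ to a morphism $\cC\to\cD$ of smooth affine $\bZ[1/N]$-schemes lying over $f$. Let $p$ be a large prime.

The cokernel of $\dO(X)\to\dO(\cC)$ has finite rank. By Lemma~\ref{lem:classes}(2), the classes $\delta(a)$ with $a\in\dO(X)$ therefore restrict to a subgroup of finite index in $\rH^2_p(\cC)=\dO(\cC_p)$. So the image of $\rH^2_p(Y)$ has finite index as well. This image is contained in the image of $\rH^2_p(\cD)=\dO(\cD_p)$. Hence $\dO(\tilde C)/\dO(\tilde D)$ has finite dimension over $\bQ$, and $\tilde C\to\tilde D$ is an isomorphism. Now apply Lemma~\ref{lem:test}.
\end{proof}

\subsection{The closed fibres}
We write $X^\flat\subseteq X$ for the reduced closure of the union of the irreducible components of $X_\bQ$ of positive dimension.

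\begin{prop}\label{prop:integral}
Assume that $f_\bQ$ is almost injective and that $\rH^2_p(Y)\to\rH^2_p(X)$ has finite kernel for all $p$. Then $f$ restricts to a finite surjective map $X^\flat\to Y^\flat$.
\end{prop}

\begin{proof}
Let $Y_1$ be an irreducible component of $Y^\flat$, and let $V$ be the normalisation of $\dO(Y_1)$. At most one component $X_1$ of $X$ dominates $Y_1$, and if it exists, it is birational to $Y_1$. Let $W$ be the normalisation of $\dO(X_1)$, or $W=0$ if there is no such component.

\smallskip
\textit{Step 1:} Let $\xi\subset V$ be a prime of height $1$ containing a prime number $p$. We claim that some prime of $W$ lies over $\xi$. Suppose not. Then $(W/pW)\otimes_VV_\xi=0$, so there is $g_1\in V\setminus\xi$ whose image lies in $pW$.

Let $F\subset Y_\bQ$ be the union of the components of $Y_\bQ$ other than $Y_{1,\bQ}$ and of the images of the components of $X_\bQ$ other than $X_{1,\bQ}$. This is a closed set that does not contain $Y_{1,\bQ}$. Take a function on $Y_\bQ$ that vanishes on $F$ but not on $Y_{1,\bQ}$, and multiply it by a non-zero element of the conductor of $V_\bQ$ over $\dO(Y_{1,\bQ})$. We obtain $c\in V_\bQ\setminus\{0\}$ such that every $a\in cV_\bQ$ extends to a function $\tilde a$ on $Y_\bQ$ vanishing on $F$.

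The ideal $\mathfrak c=cV_\bQ\cap V$ is non-zero, and $V/\mathfrak c$ has no $p$-torsion. So $\mathfrak c\not\subseteq\xi$. Choose $g_2\in\mathfrak c\setminus\xi$ and put $g=g_1^2g_2$.

Let $Y^+$ be the normalisation of $Y$ in $Y_\bQ$, and define $X^+$ likewise. These schemes are finite over $Y$ and $X$ and have the same generic fibres. Hence $\Psi^1(Y^+)=\Psi^1(Y)$ and $\Psi^1(X^+)=\Psi^1(X)$. Integrality can be checked on irreducible components, so for $a\in gV$ we have
\[
\tilde a\in\dO(Y^+)\qquad\text{and}\qquad f^*\tilde a\in p^2\,\dO(X^+).
\]
By Lemma~\ref{lem:classes}(1), the class $\theta(\tilde a)\in\Psi^1(Y)$ dies in $\Psi^1(X)$. So $\partial\theta(\tilde a)\in\rH^2_p(Y)$ dies in $\rH^2_p(X)$. The pull back of $\partial\theta(\tilde a)$ to $\Spec V$ is $\delta(a)$. By Lemma~\ref{lem:classes}(3), this gives infinitely many classes in the kernel of $f^*$, a contradiction.

\smallskip
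\textit{Step 2:} Primes $\xi$ as in Step 1 exist, so $X_1$ exists. A local ring of $W$ that dominates the valuation ring $V_\xi$ is equal to it. Hence $W\subseteq V_\xi$ for every such $\xi$. Moreover $W_\bQ=V_\bQ$, because $f_\bQ$ is finite. Since $V$ is normal, we conclude that $W=V$. So $X_1\to Y_1$ is finite and surjective.

The components $X_1$ obtained in this way cover $Y^\flat$. Since $f_\bQ$ is almost injective, $X^\flat$ has no further components.
\end{proof}

\begin{prop}\label{prop:reduce}
Assume that $f$ induces isogenies on $\rH^1(-,\bZ/p)$ and $\rH^2(-,\bZ/p)$ for all $p$. Then there is a closed subscheme $Z\subseteq Y$, with preimage $Z'\subseteq X$, such that
\begin{enumerate}[label=(\roman*)]
\item $Z$ and $Z'$ are quasi-finite over $\bZ$,
\item $f$ is a universal homeomorphism over $Y\setminus Z$, and
\item if $f$ is a cohomology equivalence, then so is $Z'\to Z$.
\end{enumerate}
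\end{prop}

\begin{proof}
By \eqref{eq:isogeny}, Propositions~\ref{prop:generic} and~\ref{prop:integral} apply.

\smallskip
\textit{Step 1:} Fix $p$. Let $G$ be a constructible sheaf whose restriction to the generic fibre has finite support. The cohomology of $i^*\rR j_*G$ is a finite sum of Galois cohomology groups of $p$-adic fields with finite coefficients, so it is finite.

Since $X_\bQ\setminus X^\flat_\bQ$ is a finite set of isolated points, it follows that $\Psi^n(X)\to\Psi^n(X^\flat)$ is an isogeny. The same holds for $Y$. The map $f^\flat:X^\flat\to Y^\flat$ is finite, and $\bZ/p\to f^\flat_*\bZ/p$ is injective with a cokernel $G$ as above. So $\Psi^n(Y^\flat)\to\Psi^n(X^\flat)$ is an isogeny, and therefore so is $\Psi^n(Y)\to\Psi^n(X)$.

Apply the five lemma modulo finite groups to \eqref{eq:les}. It shows that $\rH^1(Y_p,\bZ/p)\to\rH^1(X_p,\bZ/p)$ is an isogeny. By Proposition~\ref{prop:charp}, the map $X_p\to Y_p$ is almost injective and misses only finitely many points. In particular $f$ is quasi-finite.

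\smallskip
\textit{Step 2:} Let $X^c$ be the closure of the set of isolated points of $X_\bQ$, and let $X''$ be the union of the other irreducible components of $X$. Each of the latter lies in $X^\flat$ or in some $X_p$. So $X''\to Y$ is finite.

Let $T\subseteq Y$ be the constructible set of points whose geometric fibre does not consist of exactly one point. It meets every fibre of $Y\to\Spec\bZ$ in finitely many closed points of that fibre. Hence the closure $Z$ of $T\cup f(X^c)$ satisfies (i). Since $X\setminus Z'\subseteq X''$, it also satisfies (ii).

Let $w:Y\setminus Z\to Y$ and $w':X\setminus Z'\to X$ be the inclusions. The sheaf $w'_!\bZ/p$ is supported on $X''$, which is finite over $Y$. A comparison of stalks gives $\rR f_*w'_!\bZ/p=w_!\bZ/p$. Now (iii) follows from the five lemma.
\end{proof}

\section{Arithmetic curves}\label{sec:curves}

We recall some consequences of class field theory. Let $L$ be a number field with $r_1$ real and $r_2$ complex places, and let $U\subseteq\Spec\dO_L$ be the complement of a finite set $S$ of closed points. We write $\chi$ for the alternating sum of the dimensions of the cohomology groups.
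\begin{enumerate}[label=(\Alph*)]
\item If $p$ is odd or $r_1=0$, then
\[
\chi(U,\bZ/p)=r_1+r_2-\sum_{v\in S,\ v\mid p}[L_v:\bQ_p].
\]
This combines Tate's formulas $\chi(U[1/p],\bZ/p)=-r_2$ and $\chi(L_v,\bZ/p)=-[L_v:\bQ_p]$ for $v\mid p$, see \cite[I.2.8, I.5.1, II.2.9]{Mil}.
\item $\rH^4(U,\bZ/2)\simeq(\bZ/2)^{r_1}$. If $r_1=0$ and $S=\emptyset$, then $\rH^3(U,\bZ/2)\simeq\bZ/2$. Both follow from Artin--Verdier duality \cite[II.2.3, II.3.1]{Mil}.
\item $\rH^1(U,\bZ/p)=0$ for almost all $p$, by the finiteness of ray class groups.
\end{enumerate}

Let $Z$ be reduced, affine and quasi-finite over $\bZ$. Its normalisation $\nu:\tilde Z\to Z$ is a disjoint union of such schemes $U$ and of spectra of finite fields. The cokernel of $\bZ/p\to\nu_*\bZ/p$ is supported at finitely many closed points, so it has $\chi=0$ and no cohomology in degrees above $1$. Consequently $Z$ and $\tilde Z$ have the same $\chi$, and the same cohomology in degrees at least $3$. For almost all $p$ we obtain
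\begin{equation}\label{eq:count}
\#Z(\bC)=2\,\chi(Z,\bZ/p)-\dim\rH^4(Z,\bZ/2).
\end{equation}

\begin{prop}\label{prop:curves}
A cohomology equivalence $g:Z'\to Z$ of affine schemes quasi-finite over $\bZ$ is a universal homeomorphism.
\end{prop}

\begin{proof}
We may assume that $Z$ and $Z'$ are reduced and connected.

\smallskip
\textit{Step 1:} Let $z$ be a closed point on an irreducible curve $C\subseteq Z$. Then
\begin{equation}\label{eq:zero}
\rH^1(C,\bZ/p)\to\rH^1(z,\bZ/p)\quad\text{is zero for almost all }p.
\end{equation}
Indeed, by (C) every class dies on the normalisation of $C$, hence at a point above $z$. The residue degree of that point over $z$ is prime to almost all $p$.

We claim that the closure $Z_1$ of $g(Z')$ equals $Z$. Suppose not. Then all irreducible components of $Z$ are curves. If $Z_1$ is a point, then so is $Z'$. In that case the map $\rH^1(Z,\bZ/p)\to\rH^1(Z',\bZ/p)\neq0$ is zero for large $p$ by \eqref{eq:zero}, which is impossible.

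So $Z_1$ is a union of components of $Z$. Let $Z_2$ be the union of the others. Then $T=Z_1\cap Z_2$ is a non-empty finite set of closed points. By \eqref{eq:zero} and the Mayer--Vietoris sequence, for large $p$ the non-zero group $\rH^1(T,\bZ/p)$ injects into the kernel of $\rH^2(Z,\bZ/p)\to\rH^2(Z_1,\bZ/p)$. This contradicts the injectivity of $g^*$.

\smallskip
\textit{Step 2:} By Step 1, the map $Z'(\bC)\to Z(\bC)$ is surjective. By \eqref{eq:count} it is bijective. So $g$ is an isomorphism over the complement of finitely many closed points.

The cone of $\bZ/p\to\rR g_*\bZ/p$ thus has finite support. Its cohomology is a direct sum of local contributions, each of which must vanish. In other words, if $Z^h$ is the henselisation at a closed point $z$, then
\[
Z'\times_ZZ^h\to Z^h
\]
is a cohomology equivalence.

\smallskip
\textit{Step 3:} The scheme $Z'\times_ZZ^h$ is connected, separated and quasi-finite over $Z^h$. So either it is local and finite over $Z^h$, or it is the spectrum of the henselisation of a number field $L$ at a finite place $v$. In the second case, let $p$ be the residue characteristic. The Euler characteristic of $\bZ/p$ is then $-[L_v:\bQ_p]$, whereas $\chi(Z^h,\bZ/p)=0$. So the first case holds.

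Let $z'$ be the closed point above $z$. The map on $\rH^1(-,\bZ/p)=\bZ/p$ is multiplication by $[\kappa(z'):\kappa(z)]$. It is bijective for every prime $p$, so this degree is $1$. As $z$ was arbitrary, $g$ is finite and bijective with trivial residue field extensions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication from (a) to (b) is the topological invariance of the \'etale site, and (b) clearly implies (c). Assume (c). Over a field, Corollary~\ref{cor:field} gives (a).

Over $\bZ$, we may assume that $X$ and $Y$ are reduced. By Propositions~\ref{prop:reduce} and~\ref{prop:curves}, $f$ is a universal homeomorphism over $Z$ and over $Y\setminus Z$. So it is surjective and radicial. It is also finite, because $X$ is the union of the closed subschemes $Z'$ and $X''$ from the proof of Proposition~\ref{prop:reduce}, and both are finite over $Y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:contractible}]
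Suppose that $Z$ is affine of finite type over $\bZ$ and has the cohomology of a point. We may assume that it is reduced. Proposition~\ref{prop:reduce}, applied to $\emptyset\to Z$, shows that $Z$ is quasi-finite over $\bZ$. By (B) and \eqref{eq:count}, $Z_\bQ$ is the spectrum of an imaginary quadratic field. Since $\chi(Z,\bZ/p)=1$ for all $p$, the set $S$ in (A) is empty. Then $\rH^3(Z,\bZ/2)\neq0$ by (B), a contradiction.
\end{proof}

\section{Beyond affine schemes}\label{sec:smooth}

\subsection{Smooth schemes over an affine target}
We use the following form of absolute purity \cite{Fuj}. Let $Z$ be a non-empty closed subset of codimension $c$ in a regular excellent scheme on which the prime $\ell$ is invertible. Then the cohomology of $\mu_\ell^{\otimes m}$ with support in $Z$ vanishes in degrees below $2c$, and for $m=c$ it is non-zero in degree $2c$.

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
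We may assume that $X$ and $Y$ are connected. Put $A=\dO(Y)$ and $B=\dO(X)$, and fix a prime $\ell$ that is invertible in $R$. We call the case where $R=\bZ[1/N]$ and $\dim Y_\bQ=0$ \emph{exceptional}.

\smallskip
\textit{Step 1:} We show that $Y_1=\Spec B\to Y$ is a finite universal homeomorphism, apart from the exceptional case, where we show only that $B_\bQ$ is a field. Let $b\in B$.

Suppose that $R=k$ is a field of characteristic $p$. Let $B_1$ be the integral closure of $(f^*A)[b]$ in $k(X)$. It is a finitely generated subalgebra of $B$. In
\[
A/\wp A\to B_1/\wp B_1\to B/\wp B\to\rH^1(X,\bZ/p)
\]
the last two maps are injective and the composite is bijective. So the first map is bijective, and $\Spec B_1\to Y$ is a universal homeomorphism by Corollary~\ref{cor:field}. Thus every $b\in B$ is integral over $A$, and $B=B_1$.

Now suppose that $R=\bZ[1/N]$, and put $B_1=(f^*A)[b]$. By \eqref{eq:isogeny} and Lemma~\ref{lem:classes}(2), the map $A/pA\to\dO(X_p)$ is an isogeny for odd $p$. For large $p$, the ring $B_1/pB_1$ is reduced and $X_p$ has dense image in its spectrum, so $B_1/pB_1\subseteq\dO(X_p)$. By generic freeness, $\coker(A\to B_1)$ has finite rank. In the exceptional case this shows that $b$ is algebraic over $\bQ$, as required.

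Otherwise $A\to B$ is injective, because a non-zero element of the kernel would generate an infinite ideal of $A/pA$ for large $p$. So $B_{1,\bQ}$ is finite and birational over the normal ring $A_\bQ$, hence equal to it. For every $p$ the map $\rH^2_p(Y)\to\rH^2_p(\Spec B_1)$ has finite kernel, since its composite with the pull back to $X$ does. By Proposition~\ref{prop:integral}, $B_1$ is finite over $A$. Thus $B_1=A$, and so $B=A$.

\smallskip
\textit{Step 2:} Let $K$ be the fraction field of $B$. Then $\dO(X_K)=K$. We claim that $X_K=\Spec K$.

By \cite[Theorem 4.1]{dJ}, an irreducible component of $X_{\bar K}$ has an alteration $V$ that is open in a smooth projective variety $\bar V$ over $\bar K$. The variety $V$ descends to an integral scheme $V_0$ over a finite extension of $K$, proper and generically finite over $X_K$. Since $X_K$ is normal, the minimal polynomial of a regular function on $V_0$ has coefficients in $\dO(X_K)=K$. Hence $\dO(V)=\bar K$.

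Let $D$ be the reduced divisor complementary to a dense affine open of $X$. Its class in $\rH^2(X,\mu_{\ell^n})$ comes from $Y$, and so it dies on $V$. Therefore $D|_V$ lies in $\ell^n\Pic(V)$ for all $n$.

Extend $D|_V$ to an effective divisor $\bar D$ on $\bar V$ that contains every boundary divisor. Functions on $X\setminus D$ pull back to rational functions with poles only along $\bar D$, so $\bar D$ is big. The quotient of $\NS(\bar V)$ by the boundary divisors is finitely generated. The class of $\bar D$ in it is divisible by all powers of $\ell$, hence torsion. So a positive multiple of $\bar D$ is numerically equivalent to a divisor $E$ supported on $\bar V\setminus V$. Bigness is a numerical property, so $E$ is big. But the sections of multiples of $E$ lie in $\dO(V)=\bar K$. Hence $\dim V=0$, which proves the claim.

In the exceptional case, $X$ is now separated and \'etale over $\bZ[1/N]$. It is therefore affine, and Theorem~\ref{thm:main} applies. In the other cases we have a birational morphism $f_1:X\to Y_1$, and it remains to show that $f_1$ is an isomorphism. The scheme $Y_1$ is normal. It is also $\bQ$-factorial, being finite and radicial over the regular scheme $Y$.

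\smallskip
\textit{Step 3:} Let $P\subset Y_1$ be a prime divisor, and suppose that its generic point is not in $f_1(X)$. Choose $s\in K$ whose only pole on $Y_1$ is $P$. Choose $h\in B$ that vanishes on $f_1(X)\cap P$ but not on $P$. For large $n$, the function $h^ns$ is regular on $X$ but does not lie in $B$. This is absurd. So $f_1$ is an isomorphism over an open set $U\subseteq Y_1$ whose complement has codimension at least $2$. We also regard $U$ as an open subset of $X$.

By purity on $Y$, the map $\rH^n(Y,\mu_\ell)=\rH^n(Y_1,\mu_\ell)\to\rH^n(U,\mu_\ell)$ is bijective for $n\leq2$. Hence so is $\rH^n(X,\mu_\ell)\to\rH^n(U,\mu_\ell)$. Thus $\rH^2_{X\setminus U}(X,\mu_\ell)=0$, and $X\setminus U$ has codimension at least $2$.

\smallskip
\textit{Step 4:} Let $X\setminus D$ be any dense affine open of $X$, and let $D_1\subset Y_1$ be the closure of $D\cap U$. Since $D_1$ is $\bQ$-Cartier, $Y_1\setminus D_1$ is affine and $f_1^{-1}(D_1)$ has pure codimension $1$. By Step 3, $f_1^{-1}(D_1)=D$. The map $X\setminus D\to Y_1\setminus D_1$ of normal affine schemes is an isomorphism in codimension $1$, hence an isomorphism. It follows that $f_1$ is an open immersion.

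Suppose that $Y\setminus f(X)$ is non-empty, of codimension $c$. By purity, $\mu_\ell^{\otimes c}$ has non-zero cohomology with support in this set. This is impossible, because $f$ is an equivalence.
\end{proof}

\subsection{Examples on the hypotheses}\label{sec:examples}

The first example shows that no prime can be left out of condition (c) in Theorem~\ref{thm:main}.

\begin{ex}
Let $f:\bA^1_\bZ\to\bA^1_\bZ$ be given by $t\mapsto pt$, and let $\ell\neq p$. Over $\bZ[1/p]$ the map $f$ is an isomorphism. Over $\bZ[1/\ell]$ it induces isomorphisms on $\rH^n(-,\bZ/\ell)$ by homotopy invariance. By Mayer--Vietoris it induces isomorphisms on $\rH^n(-,\bZ/\ell)$ over $\bZ$.
\end{ex}

Over $\bZ$, the affineness of $X$ cannot be dropped from Theorem~\ref{thm:main}, even for regular schemes.

\begin{ex}
Let $f:X\to Y=\bA^1_\bZ$ be the blow-up of the point $y=(2,t)$. Every connected finite \'etale cover of $\bA^1_\bQ$ is of the form $\bA^1_L$, so $Y$ is simply connected by Minkowski's theorem. By purity of the branch locus, $X$ is simply connected too.

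By proper base change, the cone of $\bZ/\ell\to\rR f_*\bZ/\ell$ vanishes for $\ell=2$. For odd $\ell$ it is $\bZ/\ell(-1)[-2]$, supported at $y$. The geometric Frobenius of $\bF_2$ acts on $\bZ/\ell(-1)$ as multiplication by $2$. Since $2-1$ is a unit, the cone has no cohomology. So $f$ is an \'etale homotopy equivalence.
\end{ex}

Finally, for the implication from (c) to (a) it is not enough that the morphism be affine.

\begin{ex}
Let $k\neq\overline{\bF}_p$ be algebraically closed of characteristic $p$. Let $L$ be a line bundle of degree $0$ and infinite order on an elliptic curve $E/k$, and let $f:X\to E$ be its total space. The bundles $L^{-m}$ with $m>0$ have no cohomology, so $\rH^n(X,\dO_X)=\rH^n(E,\dO_E)$. By Artin--Schreier theory at $p$ and homotopy invariance away from $p$, the map $f$ is a cohomology equivalence.
\end{ex}

\begin{thebibliography}{CHW24}

\bibitem[Ach17]{Ach} P.~Achinger, \emph{Wild ramification and $K(\pi,1)$ spaces}, Invent. Math. \textbf{210} (2017), 453--499.

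\bibitem[AM69]{AM} M.~Artin, B.~Mazur, \emph{Etale homotopy}, Lecture Notes in Math. \textbf{100}, Springer, 1969.

\bibitem[BGH18]{BGH} C.~Barwick, S.~Glasman, P.~Haine, \emph{Exodromy}, arXiv:1807.03281.

\bibitem[BK86]{BK} S.~Bloch, K.~Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES \textbf{63} (1986), 107--152.

\bibitem[CHW24]{CHW} M.~Carlson, P.~J.~Haine, S.~Wolf, \emph{Reconstruction of schemes from their \'etale topoi}, arXiv:2407.19920.

\bibitem[Del77]{SGA} P.~Deligne, \emph{Cohomologie \'etale} (SGA $4\frac12$), Lecture Notes in Math. \textbf{569}, Springer, 1977.

\bibitem[Fuj02]{Fuj} K.~Fujiwara, \emph{A proof of the absolute purity conjecture (after Gabber)}, Algebraic geometry 2000, Azumino, Adv. Stud. Pure Math. \textbf{36} (2002), 153--183.

\bibitem[HR74]{HR} M.~Hochster, J.~L.~Roberts, \emph{Rings of invariants of reductive groups acting on regular rings are Cohen--Macaulay}, Adv. Math. \textbf{13} (1974), 115--175.

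\bibitem[HSS14]{HSS} A.~Holschbach, J.~Schmidt, J.~Stix, \emph{\'Etale contractible varieties in positive characteristic}, Algebra Number Theory \textbf{8} (2014), 1037--1044.

\bibitem[dJ96]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[Kur88]{Kur} M.~Kurihara, \emph{Abelian extensions of an absolutely unramified local field with general residue field}, Invent. Math. \textbf{93} (1988), 451--480.

\bibitem[Mil06]{Mil} J.~S.~Milne, \emph{Arithmetic duality theorems}, second edition, BookSurge, 2006.

\bibitem[SS16]{SS} A.~Schmidt, J.~Stix, \emph{Anabelian geometry with \'etale homotopy types}, Ann. of Math. \textbf{184} (2016), 817--868.

\bibitem[Voe90]{Voe} V.~Voevodsky, \emph{\'Etale topologies of schemes over fields of finite type over $\bQ$}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{54} (1990), 1155--1167.

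\end{thebibliography}

\end{document}
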